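\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\FF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\HA}{\mathbb H}
\newcommand{\sH}{\mathsf H}
\newcommand{\sh}{\mathsf h}
\newcommand{\sw}{\mathsf w}
\newcommand{\sv}{\mathsf v}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\step}[1]{\medskip\noindent\underline{Step #1:}}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\title{Bethe's formula for the Lamb shift at arbitrary coupling in non-relativistic QED}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We derive Bethe's formula for the Lamb shift from the spinless Pauli-Fierz Hamiltonian of a hydrogen-like atom. The photons are massless, the ultraviolet cutoff is fixed, and the fine structure constant $\alpha$ need not be small. As $Z\alpha\to0$ we determine the position and the width of every level up to an error $o(\alpha(Z\alpha)^4)$. All higher orders in $\alpha$ are absorbed into constants of the free electron, one of which is its effective mass. As corollaries we obtain the $2S$--$2P$ splitting and, for fixed $Z$, all levels up to $o(\alpha^5)$.
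\end{abstract}

\section{Introduction}

The Pauli-Fierz Hamiltonian of an atom is self-adjoint on the free domain for every value of the charge, as shown by Hiroshima \cite{Hi02} and by Hasler and Herbst \cite{HH08}. One can therefore ask, without recourse to perturbation theory, whether it has the spectrum that physics attributes to it. Its best known prediction is Bethe's formula for the Lamb shift \cite{Be}. Bethe applied second order perturbation theory to eigenvalues embedded in the continuum, and removed by hand the term that belongs to the mass of the electron. Lieb and Loss \cite{LL99,LL02} asked for a non-perturbative version of this picture: Schr\"odinger's theory with a renormalized mass, up to radiative corrections.

We prove such a result for a spinless electron and a static nucleus of charge $Z$. The only small parameter is the Bohr velocity $Z\alpha$. The Bohr levels, the Lamb shift including the Bethe logarithm, and the rates of spontaneous emission all take their textbook form, with the exact effective mass in place of the bare one. In particular the coefficient of $(Z\alpha)^4\log Z\alpha$ receives no other correction from higher orders in $\alpha$. The error is uniform for $\alpha$ in any bounded set, so the theorem covers both fixed large $\alpha$ and the regime $\alpha\to0$ at fixed $Z$. We do not treat spin, and we do not remove the ultraviolet cutoff; for the effective mass at large cutoff see \cite{Fu}.

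The closest earlier results that we know concern small $\alpha$. Hainzl and Seiringer \cite{HaS} carried out mass renormalization and recovered Bethe's formula to first order in $\alpha$. Barbaroux, Chen, Vougalter and Vugalter \cite{BCVV} expanded the binding energy of the ground state up to $o(\alpha^5\log\alpha^{-1})$; see \cite{BV} for the case with spin. When the cutoff is tied to the Rydberg energy, resonances and lifetimes were obtained in \cite{BFS,HHH} and expansions of the ground state in \cite{BFP,HH11}. Such a cutoff excludes the photons between the Rydberg energy and the rest energy, which produce the large logarithm.

Section 2 contains the theorem and Section 3 its corollaries. The proof in Section 4 divides the photons at an energy $\sigma$ slightly above the Rydberg energy, as is customary in physics \cite{FW}. We first study the free electron with infrared cutoff $\sigma$. The main observation is that the diamagnetic inequality makes soft photons a small form perturbation at any coupling (Lemma \ref{lem:soft}). We then add the nucleus. The hard photons spread out the position of the electron, which gives the logarithm in the way proposed by Welton \cite{We} (Lemma \ref{lem:hard}). Finally we restore the soft photons by a pull-through identity (Lemma \ref{lem:pull}), and $\sigma$ cancels. The consequences of positivity that we need are derived in the Appendix.

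\section{Model and Statement of Result}

We set $\hbar$, the speed of light and the bare mass equal to one. Fix arbitrary numbers $\Lambda,\alpha_0\in(0,\infty)$ and let $0<\alpha\le\alpha_0$. Constants $C,c>0$ and the symbols $O(\cdot)$, $o(\cdot)$ may depend on $\Lambda$, $\alpha_0$ and the atomic level, but are always uniform in $\alpha$.

Let $\FF$ be the bosonic Fock space over $L^2(\R^3\times\{1,2\})$, with vacuum $\Omega$, and let $H_f=d\Gamma(|k|)$ and $P_f=d\Gamma(k)$. We suppress the polarization index and include its sum in $\int dk$. With real orthonormal polarization vectors $\mathbf e(k)\perp k$, put
$$
A(x)=\int G(k)\big(e^{ik\cdot x}a(k)+e^{-ik\cdot x}a^*(k)\big)dk,\qquad
G(k)=\frac{\sqrt\alpha}{2\pi}\,\frac{1(|k|\le\Lambda)}{\sqrt{|k|}}\,\mathbf e(k).
$$
Integration over the angles gives
\begin{equation}\label{eq:angle}
\int G_i(k)G_j(k)F(|k|)\,dk=\gamma\,\delta_{ij}\int_0^\Lambda F(k)\,k\,dk,\qquad \gamma:=\frac{2\alpha}{3\pi}.
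\end{equation}
We regard $\eps:=Z\alpha$ as an independent parameter. The Hamiltonian of the atom is
$$
H_{\rm at}=\tfrac12(p+A(x))^2+H_f-\frac{\eps}{|x|}\qquad\text{on } L^2(\R^3)\otimes\FF .
$$
It is self-adjoint on $D(p^2+H_f)$, see \cite{Hi02,HH08}. For $\eps=0$, conjugation with $e^{iP_f\cdot x}$ turns it into the direct integral over $P\in\R^3$ of
$$
H(P)=\tfrac12(P-P_f+A(0))^2+H_f .
$$
These operators are self-adjoint on $D(P_f^2)\cap D(H_f)$, see \cite{Hi07}. Let $E(P)=\inf\spec H(P)$ and $E=E(0)$.

\begin{lemma}\label{lem:free}
$E$ is a simple eigenvalue of $H(0)$, and as $P\to0$,
$$
E(P)=E+\frac{P^2}{2m}+b|P|^4+O(|P|^6),\qquad 1\le m\le1+C\alpha,\quad |b|\le C\alpha .
$$
\end{lemma}

We denote the normalized ground state by $\psi$. Its existence and uniqueness for all $\alpha$ are due to \cite{HS} and \cite{Hi07}, and the effective mass $m$ was studied for small $\alpha$ in \cite{BCFS,FP}. We prove the whole lemma in Section 4, because we need quantitative versions of it.

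Let $h=p^2/2m-1/|x|$ and $e_n=-m/2n^2$. Let $\varphi$ be a normalized eigenfunction of $h$ with eigenvalue $e_n$ and angular momentum $l$. With $X=h-e_n$ and $X_-=\max(-X,0)$ define
$$
\log k_0(n,l)=\frac{n^3}{2m^3}\sum_j\Big\la p_j\varphi,X\log\frac{2|X|}{m}\,p_j\varphi\Big\ra,\qquad
\Gamma_{nl}=\frac4{3m^3}\sum_j\la p_j\varphi,X_-p_j\varphi\ra .
$$
These are the Bethe logarithm and the Einstein coefficient for dipole emission. By scaling they do not depend on $m$. Put $\varphi_\eps(x)=\eps^{3/2}\varphi(\eps x)$. The dressed electron in this orbital is the unit vector
$$
\Psi_{nl}(x)=\varphi_\eps(x)\,e^{-iP_f\cdot x}\psi .
$$

\begin{theorem}\label{thm:main}
There is a number $\kappa=\kappa(\alpha,\Lambda)>0$ with $|\log\kappa|\le C$ such that the complex energies
\begin{align*}
\lambda_{nl}=E-\frac{m\eps^2}{2n^2}
&+\frac{4\alpha m\eps^4}{3\pi n^3}\Big(\delta_{l0}\log\frac{2\kappa}{m\eps^2}-\log k_0(n,l)\Big)\\
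&+b\,\eps^4\|p^2\varphi\|^2-\frac i2\,\alpha m\eps^4\,\Gamma_{nl}
\end{align*}
have the following properties as $\eps\to0$, uniformly in $0<\alpha\le\alpha_0$.
\begin{itemize}
\item[(a)] $\inf\spec H_{\rm at}=\lambda_{10}+o(\alpha\eps^4)$.
\item[(b)] For all $n>l\ge0$ and all $\tau<\infty$,
$$
\sup_{0\le t\le\tau/(\alpha\eps^4)}\big|\la\Psi_{nl},e^{-itH_{\rm at}}\Psi_{nl}\ra-e^{-it\lambda_{nl}}\big|\longrightarrow0 .
$$
\end{itemize}
\end{theorem}

\noindent{\bf Remark.} Part (b) determines $\lambda_{nl}$ up to $o(\alpha\eps^4)$. It says that on this energy scale the spectral measure of $\Psi_{nl}$ is a Lorentzian with center $\re\lambda_{nl}$ and full width $\alpha m\eps^4\Gamma_{nl}$, or a point mass if $\Gamma_{nl}=0$. Like $m$ and $b$, the constant $\kappa$ is a property of the free electron; it is defined in Lemma \ref{lem:asym} (c). It takes the place of the cutoff that Bethe set equal to the rest energy.

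\section{Applications}

We use the values $\|p^2\varphi\|^2=m^4\big(\frac8{(2l+1)n^3}-\frac3{n^4}\big)$, $\Gamma_{20}=0$ and $\Gamma_{21}=(2/3)^8$, see \cite{BS}. Inserting them in Theorem \ref{thm:main} gives the splitting of the first excited level.

\begin{corollary}
For every $\alpha>0$ the $2S$ and $2P$ lines are separated by
$$
\lambda_{20}-\re\lambda_{21}=\frac{\alpha m\eps^4}{6\pi}\Big(\log\frac{2\kappa}{m\eps^2}-\log k_0(2,0)+\log k_0(2,1)\Big)+\frac23\,b\,m^4\eps^4 .
$$
For small $\eps$ this is positive, and large compared with the width $(2/3)^8\alpha m\eps^4$ of the $2P$ line.
\end{corollary}

For a fixed nucleus and small $\alpha$ the constants can be computed.

\begin{corollary}
Fix $Z$ and let $\alpha\to0$. Then Theorem \ref{thm:main}, whose error is now $o(\alpha^5)$, remains true with $\kappa$ and $b$ replaced by
$$
\kappa_0=\frac{2\Lambda}{2+\Lambda}\,e^{-\Lambda/(2+\Lambda)},\qquad
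b_0=-\frac{2\alpha}{15\pi}\Big(1-\frac4{(2+\Lambda)^2}\Big).
$$
\end{corollary}

\begin{proof}
By Lemma \ref{lem:asym} below, $\log\kappa$ and $b/\alpha$ are the limits as $\sigma\to0$ of $m^2g_\sigma/\gamma+\log\sigma$ and $b_\sigma/\alpha$. Here $g_\sigma$ and $b_\sigma$ belong to the model with infrared cutoff $\sigma$. The limits are uniform in $\alpha$, so we may let $\alpha\to0$ first. At fixed $\sigma$, regular perturbation theory gives
$$
\frac{g_\sigma}{\gamma}\to\int_\sigma^\Lambda\frac{k\,dk}{(k+k^2/2)^2},\qquad
\frac{b_\sigma}{\alpha}\to-\frac{2}{15\pi}\int_\sigma^\Lambda\frac{k^3\,dk}{(k+k^2/2)^3}.
$$
Hence $\kappa\to\kappa_0$ and $b=b_0+o(\alpha)$.
\end{proof}

\section{Proofs}

For $\sigma\ge0$ let $\FF_\sigma\subset\FF$ be the Fock space of the photons with $|k|>\sigma$, and let $A_\sigma$ be their contribution to $A(0)$. On $\FF_\sigma$ define
$$
v_\sigma=A_\sigma-P_f,\qquad H_\sigma(P)=\tfrac12(P+v_\sigma)^2+H_f .
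$$
Let $E_\sigma(P)=\inf\spec H_\sigma(P)$, $E_\sigma=E_\sigma(0)$ and $T_\sigma(P)=H_\sigma(P)-E_\sigma$. The trial state $\Omega$ gives $0\le E_\sigma\le C\alpha$.

For $0\le\sigma'\le\sigma$ we call the photons with $\sigma'<|k|\le\sigma$ soft, and write $A_s,H_f^s,P_f^s$ for their contributions. Then
\begin{gather*}
H_{\sigma'}(P)=H^0(P)+W(P)+\tfrac12A_s^2,\\
H^0(P)=H_\sigma(P-P_f^s)+H_f^s,\qquad W(P)=A_s\cdot(P-P_f^s+v_\sigma).
\end{gather*}
The usual bound on field operators reads
\begin{equation}\label{eq:A2}
A_s^2\le C\alpha\sigma(H_f^s+\sigma).
\end{equation}

\begin{lemma}\label{lem:pos}
The following statements hold for $P\in\R^3$.
\begin{itemize}
\item[(a)] $H^0(P)+tW(P)+\frac12t^2A_s^2\ge E_\sigma$ for all $t\in\R$.
\item[(b)] $E_\sigma(NP)-E_\sigma\le N^2(E_\sigma(P)-E_\sigma)$ for all integers $N\ge1$.
\item[(c)] $\ker(H(P)-E)$ has dimension at most one, and is trivial if $P\ne0$.
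\end{itemize}
\end{lemma}

The proof is in the Appendix. Part (a) contains $T_\sigma(P)\ge0$ and $E_\sigma\le E_{\sigma'}$. Trial states without soft photons give $E_{\sigma'}\le E_\sigma+C\alpha\sigma^2$. From $T_\sigma(P\mp\xi)\ge0$ we get
\begin{equation}\label{eq:vel}
\pm\,\xi\cdot(P+v_\sigma)\le T_\sigma(P)+\tfrac12\xi^2,\qquad\xi\in\R^3 .
\end{equation}

\begin{lemma}\label{lem:soft}
For small $\sigma$, $0\le\sigma'\le\sigma$, $P\in\R^3$ and $\varrho>0$,
\begin{itemize}
\item[(a)] $H_f^s\le H^0(P)-E_\sigma\le4T_{\sigma'}(P)+C\sigma^2$,
\item[(b)] $\pm W(P)\le C\sqrt\alpha\,\varrho\,D_\varrho(P)$, where $D_\varrho(P):=H_f^s+\sigma+\sigma\varrho^{-2}(H^0(P)-E_\sigma)$.
\end{itemize}
\end{lemma}

\begin{proof}
Lemma \ref{lem:pos} (a) with $t=2$ gives $H_{\sigma'}(P)-E_\sigma\ge\frac12(H^0(P)-E_\sigma)-\frac12A_s^2$. With \eqref{eq:A2} this implies (a). For (b) take $t=\pm\varrho/(\sqrt\alpha\,\sigma)$ and use \eqref{eq:A2} again.
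\end{proof}

The next lemma replaces the assumption of small coupling. Its compactness argument is of the kind used in \cite{GLL,HS}.

\begin{lemma}\label{lem:gap}
There are $c,\sigma_0>0$ with the following properties.
\begin{itemize}
\item[(a)] For $0<\sigma\le\sigma_0$ the spectrum of $T_\sigma(0)$ in $[0,c\sigma]$ is the simple eigenvalue $0$.
\item[(b)] For $0\le\sigma\le\sigma_0$ and all $P$ we have $T_\sigma(P)\ge c\min(P^2,1)$.
\end{itemize}
\end{lemma}

\begin{proof}
\step1 Let $\alpha_i\to\alpha\in[0,\alpha_0]$, $P_i\to P$ and $0<\sigma_i\to0$. Let $u_i$ be unit vectors in the spectral subspaces of $T_i:=T_{\sigma_i}(P_i)$ for intervals $[0,o(\sigma_i)]$. Then a subsequence converges in norm to an element of $\ker(H(P)-E)$.

\medskip
By Lemma \ref{lem:soft} (a), for small $\omega\ge\sigma_i$ the photons with $|k|\le\omega$ have expected energy at most $o(\sigma_i)+C\omega^2$. Summing over dyadic shells, their expected number is at most $o(1)+C\omega$. Also $\la H_f\ra\le C$. So the total photon number is bounded, and the number of photons with $|k|>1/\omega$ is $O(\omega)$.

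These bounds hold on the whole spectral subspace. Hence $\int\|a(k)T_iu_i\|^2dk\to0$. The pull-through formula reads
\begin{gather*}
a(k)u_i=R_i(k)\big(a(k)T_iu_i-G(k)\cdot(P_i+v_{\sigma_i})u_i\big),\\
R_i(k)=(T_{\sigma_i}(P_i-k)+|k|)^{-1}.
\end{gather*}
On $\omega\le|k|\le1/\omega$ the functions $R_i$ are bounded and Lipschitz in norm, uniformly in $i$. Approximate them by step functions on a fixed fine partition. For every $\eta>0$ this yields a finite rank projection $\pi$ on the one-photon space with $\limsup\la u_i,d\Gamma(1-\pi)u_i\ra\le\eta$. Together with the bound on the photon number, this shows that $(u_i)$ is precompact.

The form of $H(P)$ depends continuously on $(\alpha,P)$ in the sense of relative form bounds. Thus $\limsup\la u_i,H(P)u_i\ra\le E$. Since $H(P)\ge E$, lower semicontinuity proves the claim.

\step2 Proof of (a) and (b).

\medskip
If (a) failed, there would be sequences as in Step 1, with $P_i=0$, whose spectral subspaces have dimension at least two. We would obtain two orthonormal ground states of $H(0)$, contrary to Lemma \ref{lem:pos} (c).

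Suppose that $\sigma_i\to0$, $|P_i|\ge1$ and $d_i:=E_{\sigma_i}(P_i)-E_{\sigma_i}\to0$. The $P_i$ are bounded, since a bound on the energy bounds the expectations of $P_i+v_{\sigma_i}$, $P_f$ and $A_{\sigma_i}$. Apply Lemma \ref{lem:soft} (a) to the cutoffs $\sigma_i\le\omega_i:=\max(\sigma_i,\sqrt{d_i},1/i)$. It gives vectors $\xi_i\in\R^3$ with
$$
E_{\omega_i}(P_i-\xi_i)-E_{\omega_i}+|\xi_i|\le C\omega_i^2 .
$$
By Step 1, $E$ is then an eigenvalue of some $H(P)$ with $|P|\ge1$, again contrary to Lemma \ref{lem:pos} (c). This proves (b) for $|P|\ge1$. For $0<|P|<1$ use Lemma \ref{lem:pos} (b) with $N=\lceil1/|P|\rceil$.
\end{proof}

Let $\psi_\sigma$ be the normalized ground state of $H_\sigma(0)$, chosen positive in the representation of the Appendix. It is rotation invariant. By \eqref{eq:vel}, perturbation theory in $P$ converges for $|P|\le c\sqrt\sigma$. We enlarge this radius by an iteration over scales in the spirit of \cite{Pi}.

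\begin{lemma}\label{lem:an}
Let $\theta=1/100$. There is $c>0$ such that the following holds for small $\sigma>0$, with $r:=c\sigma^\theta$.
\begin{itemize}
\item[(a)] $E_\sigma(P)$ extends analytically to complex $|P|<4r$. For $|P|\le2r$ the derivatives of $E_\sigma(P)-P^2/2$ up to order six are $O(\alpha)$, and
$|E_{\sigma'}(P)-E_\sigma(P)|\le C\alpha\sigma$ if $\sigma/2\le\sigma'\le\sigma$.
\item[(b)] For real $|P|\le2r$, $E_\sigma(P)$ is a simple eigenvalue with a gap of at least $c\sigma$. Its normalized eigenvector $\psi_\sigma(P)$ with $\la\psi_\sigma,\psi_\sigma(P)\ra>0$ satisfies
$\|\partial^\nu\psi_\sigma(P)\|\le C\sqrt\alpha\,r^{-|\nu|}$ for $|\nu|=1,2$.
\end{itemize}
\end{lemma}

\begin{proof}
For $P\in\C^3$ the operator $H_\sigma(P)$ is sectorial, and
\begin{equation}\label{eq:real}
\re H_\sigma(P)=H_\sigma(\re P)-\tfrac12|\im P|^2 .
\end{equation}
Put $\Sigma(a)=\{\zeta\in\C:\re\zeta+|\im\zeta|\le a\}$ and $\varrho_\sigma=c_1\sqrt{\sigma_1}\,(\sigma/\sigma_1)^\theta$ for $\sigma\le\sigma_1$. Note that $\varrho_\sigma^2\ge c_1^2\sigma$. We say that $I(\sigma,M)$ holds if, for $|P|<\varrho_\sigma$, the operator $H_\sigma(P)$ has an algebraically simple eigenvalue $E_\sigma(P)$, analytic in $P$, with
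$$
\|(H_\sigma(P)-E_\sigma(P)-\zeta)^{-1}\|\le M/|\zeta|,\qquad0\ne\zeta\in\Sigma(\delta\sigma).
$$
For real $P$ this eigenvalue is the bottom of the spectrum. Let $Q_\sigma(P)$ be its Riesz projection.

\step1 There are $c_1>0$, $\delta\in(0,1/4]$ and $M_1\ge1$ such that $I(\sigma_1,M_1)$ holds for every small $\sigma_1$.

\medskip
By \eqref{eq:vel}, the perturbation $P\cdot v_{\sigma_1}+P^2/2$ has form bound $O(c_1)$ relative to $T_{\sigma_1}(0)+\sigma_1$. The claim follows from Lemma \ref{lem:gap} (a) and a Neumann series. Moreover $\la\psi_{\sigma_1},v_{\sigma_1}\psi_{\sigma_1}\ra=0$ and $\|v_{\sigma_1}\psi_{\sigma_1}\|^2\le2E_{\sigma_1}\le C\alpha$. So the Feshbach formula for the projection onto $\psi_{\sigma_1}$ gives, with constants depending on $\sigma_1$,
\begin{equation}\label{eq:start}
|E_{\sigma_1}(P)-P^2/2|\le C\alpha,\qquad\|Q_{\sigma_1}(P)-Q_{\sigma_1}(0)\|\le C\sqrt\alpha .
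\end{equation}

\step2 Fix $q$ by $q^\theta=1/200$. If $I(\sigma,M)$ holds and $\varrho_\sigma M^2$ is small enough, then $I(\sigma',10M)$ holds for $q^2\sigma\le\sigma'\le q\sigma$. Moreover, for $|P|<\varrho_\sigma/4$,
\begin{equation}\label{eq:incr}
\begin{gathered}
|E_{\sigma'}(P)-E_\sigma(P)|\le C\alpha\sigma,\\
\|Q_{\sigma'}(P)-Q_\sigma(P)\otimes|\Omega\ra\la\Omega|\,\|\le C\sqrt\alpha\,\varrho_\sigma M^2 .
\end{gathered}
\end{equation}
The constants in this step do not depend on $\sigma_1$.

\medskip
Write $\varrho=\varrho_\sigma$. By \eqref{eq:real}, $\re(E_\sigma(P)-E_\sigma)\ge-\varrho^2/2$. The Borel--Carath\'eodory and Cauchy inequalities give $|E_\sigma(P)-E_\sigma|\le C\varrho^2$ and $|\nabla E_\sigma(P)|\le C\varrho\le1/12$ for $|P|\le\varrho/2$.

Let $|P|<\varrho/4$, $0\ne\zeta\in\Sigma(2\delta\sigma')$ and $z=E_\sigma(P)+\zeta$. Decompose $H^0(P)$ according to the values $(\omega,\xi)$ of $(H_f^s,P_f^s)$. Here $|\xi|\le\omega$, and either $\omega=0$ or $\omega\ge\sigma'$. We claim that in each fiber $R=(H^0(P)-z)^{-1}$ obeys
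\begin{equation}\label{eq:R0}
\|R\|\le4M/(|\zeta|+\omega).
\end{equation}
If $|\xi|\le\varrho/4$, then $z-\omega-E_\sigma(P-\xi)$ is within $\omega/12$ of $\zeta-\omega$. It therefore lies in $\Sigma(\delta\sigma)$ and has modulus at least $(|\zeta|+\omega)/4$, so $I(\sigma,M)$ applies. If $|\xi|>\varrho/4$, then \eqref{eq:real} gives $\re(H^0(P)-z)\ge\omega-C\varrho^2-\re\zeta\ge(\omega+|\zeta|)/2$. This proves \eqref{eq:R0}.

Now let $|\zeta|\ge\delta\sigma'/4$ and $D=D_\varrho(\re P)$. For $u=Rf$, the real part of $\la u,f\ra$ yields
$$
\|D^{1/2}u\|^2\le C(\omega+\sigma)\|u\|^2+C|\la u,f\ra| .
$$
Hence $\|D^{1/2}R\|^2\le CM^2/(|\zeta|+\omega)$. The same argument for the adjoint bounds $RD^{1/2}$. Taking $f=D^{1/2}f'$ we then get $\|D^{1/2}RD^{1/2}\|\le CM$.

Consider $W_t=tW(P)+\frac12t^2A_s^2$ for complex $|t|\le\sqrt{\alpha_0/\alpha}$. We have $W(P)=W(\re P)+i\im P\cdot A_s$. Thus Lemma \ref{lem:soft} (b) and \eqref{eq:A2} give $\|D^{-1/2}W_tD^{-1/2}\|\le C|t|\sqrt\alpha\,\varrho$. The Neumann series converges, and
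$$
\|(H^0(P)+W_t-z)^{-1}-R\|\le C|t|\sqrt\alpha\,\varrho M^2/|\zeta|\le1/|\zeta| .
$$
Integrate over the circle $|\zeta|=\delta\sigma'/4$. By \eqref{eq:R0} and continuity in $t$, the Riesz projection has rank one. For $t=1$ it satisfies \eqref{eq:incr}.

The enclosed eigenvalue is analytic in $t$ and stays within $\sigma$ of $E_\sigma(P)$. It is even in $t$, as one sees by changing the sign of the soft field. The Schwarz lemma gives the first bound in \eqref{eq:incr}. Finally, $|z-E_{\sigma'}(P)|\,\|(H_{\sigma'}(P)-z)^{-1}\|\le10M$ on and outside the circle, and hence also inside by the maximum principle. This is $I(\sigma',10M)$.

\step3 Conclusion.

\medskip
Choose $\sigma_1$ so small that Step 2 applies to $(\sigma_1,M_1)$. Each step at least halves $\varrho_\sigma M^2$, so the iteration reaches every $\sigma\le q\sigma_1$. Cauchy's inequality bounds the derivatives up to order six of an energy increment by $C\alpha\sigma^{1-6\theta}$, which is summable. Two small cutoffs with $\sigma/2\le\sigma'\le\sigma$ are both reached in one step from $\sigma/q$. With \eqref{eq:start} this proves (a).

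Summing \eqref{eq:incr} gives $\|Q_\sigma(P)-Q_\sigma(0)\|\le C\sqrt\alpha$ for $|P|<\varrho_\sigma$. If $r/\varrho_\sigma$ is a small constant, (b) follows from Cauchy's inequality and the formula $\psi_\sigma(P)=Q_\sigma(P)\psi_\sigma/\la\psi_\sigma,Q_\sigma(P)\psi_\sigma\ra^{1/2}$.
\end{proof}

By Lemma \ref{lem:an} (a) for $|\xi|\le r$, and by $T_\sigma\ge0$ for $|\xi|>r$,
\begin{equation}\label{eq:lip}
E_\sigma(P-\xi)\ge E_\sigma(P)-|\xi|/2,\qquad P,\xi\in\R^3,\ |P|\le r .
\end{equation}
Put $\psi_\sigma^j=\partial_j\psi_\sigma(0)=-T_\sigma(0)^{-1}v_{\sigma,j}\psi_\sigma$. This vector is orthogonal to $\psi_\sigma$. Rotation invariance allows us to define $m_\sigma$, $b_\sigma$ and $g_\sigma$ by
\begin{equation}\label{eq:taylor}
E_\sigma(P)=E_\sigma+\frac{P^2}{2m_\sigma}+b_\sigma|P|^4+O(\alpha|P|^6),\qquad
\la\psi^i_\sigma,\psi^j_\sigma\ra=g_\sigma\delta_{ij},
\end{equation}
where $|P|\le2r$. We have $m_\sigma\ge1$, and $m_\sigma\le C$ by Lemma \ref{lem:gap} (b). Hence $m_\sigma-1$ and $b_\sigma$ are $O(\alpha)$.

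\begin{lemma}\label{lem:asym}
There are numbers $m,b,\kappa$ with $|\log\kappa|\le C$, and a unit vector $\psi$, such that as $\sigma\to0$,
\begin{itemize}
\item[(a)] $E_\sigma=E-\dfrac{3\gamma\sigma^2}{4m}+O(\alpha\sigma^{5/2})$ and $\psi_\sigma=\psi+O(\sqrt\sigma)$,
\item[(b)] $\dfrac1{2m_\sigma}=\dfrac1{2m}+\dfrac{\gamma\sigma}{m^2}+O(\alpha\sigma^{4/3})$ and $b_\sigma=b+O(\alpha\sqrt\sigma)$,
\item[(c)] $g_\sigma=\dfrac\gamma{m^2}\log\dfrac\kappa\sigma+O(\alpha\sigma^{1/8})$,
\item[(d)] $\la\psi_\sigma^j,T_\sigma(0)^{-1/2}\psi_\sigma^j\ra\le C\alpha\sigma^{-1/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\sigma/2\le\sigma'\le\sigma$, and let $P$ be real with $\varrho:=\max(|P|,\sqrt\sigma)\le\sigma^{1/3}$. Write $K=H_\sigma(P)-E_\sigma(P)$, $w=P+v_\sigma$ and $u=\psi_\sigma(P)$.

By \eqref{eq:lip}, $H^0(P)$ has the ground state $u\otimes\Omega$ with a gap $c\sigma$, and $D_\varrho(P)\le C(H^0(P)-E_\sigma(P)+\sigma)$. Relative to the last operator, $W(P)$ has form bound $O(\sqrt\alpha\varrho)$ and $A_s^2$ has form bound $O(\alpha\varrho^2)$. On states with one soft photon,
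$$
H^0(P)-E_\sigma(P)=K+|k|-k\cdot w+k^2/2 .
$$
By \eqref{eq:vel} with $|\xi|=\varrho$, the last two terms have form bound $O(\varrho)$ relative to $K+|k|$. Regular perturbation theory and \eqref{eq:angle} therefore give
\begin{align}
E_{\sigma'}(P)-E_\sigma(P)&=\gamma\int_{\sigma'}^\sigma\Big(\frac32-\sum_j\la w_ju,(K+k)^{-1}w_ju\ra\Big)k\,dk+O(\alpha\varrho^3\sigma),\label{eq:dE}\\
\psi_{\sigma'}(P)&=u-\int_{\rm soft}a^*(k)(K+|k|)^{-1}G(k)\cdot wu\,dk+O(\sqrt\alpha\varrho^2).\label{eq:dpsi}
\end{align}
The phase in \eqref{eq:dpsi} agrees with our convention, because the correction has norm $O(\sqrt\alpha\varrho)$ and is orthogonal to $\FF_\sigma$.

Decompose $w_ju=\partial_jE_\sigma(P)u+u_j$ with $u_j\perp u$. The second order formula in $P$ is
\begin{equation}\label{eq:hess}
\la u_j,K^{-1}u_j\ra=\tfrac12(1-\partial_j^2E_\sigma(P))\le C .
\end{equation}
So $u_j$ contributes $O(\alpha\sigma^2)$ to \eqref{eq:dE} and $O(\sqrt{\alpha\sigma})$ to \eqref{eq:dpsi}.

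First take $P=0$. By \eqref{eq:hess} the bracket in \eqref{eq:dE} is $3/(2m_\sigma)+O(kg_\sigma)$, and $g_\sigma\le C\alpha r^{-2}$. Thus
$$
E_{\sigma'}-E_\sigma=\frac{3\gamma(\sigma^2-\sigma'^2)}{4m_\sigma}+O(\alpha\sigma^{5/2}),\qquad
\psi_{\sigma'}-\psi_\sigma=O(\sqrt{\alpha\sigma}).
$$
Next take $P$ of length $\sigma^{1/3}$ along the $j$-th axis, and subtract the case $P=0$. By Lemma \ref{lem:an}, the Taylor remainder of $E_{\sigma'}(P)-E_\sigma(P)$ beyond second order is $O(\alpha\sigma r^{-4}|P|^4)$. The remainders of the eigenvectors beyond first order are $O(\sqrt\alpha r^{-2}P^2)$. Dividing by $P^2$ and by $|P|$, respectively, we find
\begin{align}
\frac1{2m_{\sigma'}}-\frac1{2m_\sigma}&=-\frac{\gamma(\sigma-\sigma')}{m_\sigma^2}+O(\alpha\sigma^{4/3}),\nonumber\\
\psi^j_{\sigma'}&=\psi^j_\sigma-\frac1{m_\sigma}\int_{\rm soft}\frac{G_j(k)}{|k|}a^*(k)\psi_\sigma\,dk+O(\sqrt\alpha\,\sigma^{1/6}).\label{eq:dj}
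\end{align}
The two main terms in \eqref{eq:dj} are orthogonal. Hence
$$
g_{\sigma'}=g_\sigma+\gamma m_\sigma^{-2}\log(\sigma/\sigma')+O(\alpha\sigma^{1/8}).
$$
Also $b_{\sigma'}-b_\sigma=O(\alpha\sigma r^{-4})$. Summation over dyadic scales proves (a), (b) and (c). The bound on $\log\kappa$ holds because $g_\sigma=O(\alpha)$ at a fixed $\sigma$.

For (d), let $\omega\in[\sqrt\sigma,2\sqrt\sigma)$ be a dyadic multiple of $\sigma$. Let $Y=H^0(0)-E_\omega$ be formed with the cutoffs $\sigma\le\omega$. Lemma \ref{lem:soft} (a) gives $Y+\sigma\le C(T_\sigma(0)+\sigma)$. By operator monotonicity and the gap, it suffices to bound $\|(Y+\sigma)^{-1/4}\psi^j_\sigma\|$.

Iterating \eqref{eq:dj} writes $\psi^j_\sigma$ as the sum of $\psi^j_\omega$, one vector for each dyadic shell $(2^i\sigma,2^{i+1}\sigma]$, and a remainder $O(\sqrt\alpha)$. The first lies in the spectral subspace $Y\ge c\omega$. The $i$-th shell vector has norm $O(\sqrt\alpha)$ and lies in the subspace $Y\ge2^i\sigma$. The sum of the contributions is $O(\sqrt\alpha\,\sigma^{-1/4})$.
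\end{proof}

\noindent{\it Proof of Lemma \ref{lem:free}.}
By Lemma \ref{lem:asym} (a) and lower semicontinuity, $\psi$ is a ground state of $H(0)$. It is unique by Lemma \ref{lem:pos} (c). Lemma \ref{lem:soft} (b) with $\sigma'=0$ and $\varrho=\sqrt\sigma$, together with \eqref{eq:A2} and \eqref{eq:lip}, gives $|E(P)-E_\sigma(P)|\le C\sqrt\sigma$ for $|P|\le r$. Now take $\sigma=|P|^{20}$ in \eqref{eq:taylor}. \qed

\bigskip
We turn to the atom. From now on
$$
\sigma=L\eps^2,\qquad\sigma'=0,
$$
where $L$ is large. We let $\eps\to0$ at fixed $L$, and send $L\to\infty$ only at the end. Terms $o(\cdot)$ need not be uniform in $L$. Note that $r\ge c\eps^{1/50}$.

By rotation invariance we may assume that $\varphi$ is real and has magnetic quantum number zero. The \emph{sector} is the subspace of total angular momentum $l$ with third component zero. The explicit hydrogen wave functions \cite{BS} satisfy $|\hat\varphi_\eps(p)|\le C\eps^{5/2}(|p|+\eps)^{-4}$. Consequently
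\begin{equation}\label{eq:conv}
\int|p-p'|^{-a}|\hat\varphi_\eps(p')|\,dp'\le C\eps^{3/2}|p|^{-a},\qquad a=0,1,2 .
\end{equation}

On $L^2(\R^3)\otimes\FF_\sigma$ let $T=T_\sigma(p)$, $V=-\eps/|x|$ and $\HA=T+V$. This is the atom without soft photons. We have the Hardy inequality
\begin{equation}\label{eq:hardy}
|x|^{-2}\le CT .
\end{equation}
For vectors supported in $|p|\le1$ it follows from $|x|^{-2}\le4p^2$ and Lemma \ref{lem:gap} (b). For vectors supported in $|p|>1$ it follows from $|x|^{-2}\le4(p+v_\sigma)^2\le8(T+E_\sigma)$ and $T\ge c$. Since $T$ commutes with $p$, it holds in general. The same proof works for $\sigma=0$.

Let $\chi$ be a smooth radial function with $0\le\chi\le1$, equal to one on the unit ball and zero outside the ball of radius two. Put $\tilde p=\chi(p/r)p$ and $\phi(p)=\psi_\sigma(\tilde p)$. The derivative bounds of Lemma \ref{lem:an} (b) hold for $\phi$ on all of $\R^3$. Define isometries $J,J_0$ and a projection $\Pi$ by
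$$
\widehat{Jf}(p)=\hat f(p)\phi(p),\qquad J_0f=f\otimes\psi_\sigma,\qquad\Pi=J\,1(|p|\le r)J^* .
$$
Let $h^r$ be the compression of $p^2/2m+V$ to $|p|\le r$, carried to $\operatorname{Ran}\Pi$ by $J$.

\begin{lemma}\label{lem:hard}
Let $L$ be large enough and $\eps$ small.
\begin{itemize}
\item[(a)] There is an operator $\HA^\perp\ge T/4$ on $\operatorname{Ran}(1-\Pi)$ with
$\pm(\HA-h^r\oplus\HA^\perp)\le o(1)\,T$.
\item[(b)] $\HA$ has a normalized eigenvector $\Phi=J_0\varphi_\eps+o(1)$ in the sector, with eigenvalue
$$
\mu=\eps^2e_n+\eps^4\Big(\frac{\gamma L}{m^2}\|p\varphi\|^2+b\|p^2\varphi\|^2+2\pi g_\sigma|\varphi(0)|^2\Big)
+\alpha\eps^4\big(O(L^{-1/2})+o(1)\big).
$$
\end{itemize}
\end{lemma}

\begin{proof}
(a). The projection $\Pi$ commutes with $T$. On its range $T=(1+o(1))p^2/2m$. On the complement $T\ge cL\eps^2$, by Lemmas \ref{lem:gap} (b) and \ref{lem:an} (b). Since $|V|\le T/2+C\eps^2$, the compression $\HA^\perp$ of $\HA$ to the complement is at least $T/4$ for large $L$.

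We have $\|\phi(p)-\psi_\sigma\|\le C\min(|p|/r,1)$ and $VJ_0=J_0V$. Hence \eqref{eq:hardy} gives
\begin{align*}
|\la u,(VJ-JV)f\ra|&\le\|Vu\|\,\|(J-J_0)f\|+\|(J-J_0)^*u\|\,\|Vf\|\\
&\le C\eps r^{-1}\|T^{1/2}u\|\,\|pf\| .
\end{align*}
If $\Pi u=0$, then $J^*u$ is supported in $|p|>r$, and $\la J^*u,Vf\ra$ obeys the same bound. As $\eps/r\to0$, this proves (a).

\medskip\noindent
(b). By (a) and the min-max principle, any fixed number of the lowest eigenvalues of $\eps^{-2}\HA$ approach those of $h$. This holds both in the sector and in the whole space. So in the sector $\HA$ has one simple eigenvalue $\mu=\eps^2(e_n+o(1))$, at distance $c\eps^2$ from the rest of its spectrum. Let $\Phi$ be the eigenvector, and put
$$
S=(\HA-\eps^2e_n)J\varphi_\eps,\qquad\|S\|_*=\|(T+\eps^2)^{-1/2}S\| .
$$
On the complement of $\Phi$ in the sector, the forms $|\HA-\eps^2e_n|$ and $T+\eps^2$ are comparable, with constants independent of $L$. The component $u$ of $J\varphi_\eps$ orthogonal to $\Phi$ therefore obeys $\|(T+\eps^2)^{1/2}u\|\le C\|S\|_*$. As in the Kato--Temple inequality,
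\begin{equation}\label{eq:temple}
|\eps^2e_n+\la J\varphi_\eps,S\ra-\mu|=|\la u,(\HA-\mu)u\ra|\le C\|S\|_*^2 .
\end{equation}
In momentum space $S=S_1+S_2$, where
\begin{align*}
S_1(p)&=\hat\varphi_\eps(p)\big(T_\sigma(p)-p^2/2m\big)\phi(p),\\
S_2(p)&=-\frac\eps{2\pi^2}\int\frac{\phi(p')-\phi(p)}{|p-p'|^2}\,\hat\varphi_\eps(p')\,dp' .
\end{align*}

\step1 We have $\|S_1\|_*^2=o(\alpha\eps^4)$ and
$$
\la J\varphi_\eps,S_1\ra=\eps^4\big(\gamma Lm^{-2}\|p\varphi\|^2+b\|p^2\varphi\|^2\big)+o(\alpha\eps^4).
$$

For $|p|\le r$ the operator $T_\sigma(p)$ acts on $\phi(p)$ as the number $E_\sigma(p)-E_\sigma$. By \eqref{eq:taylor} and Lemma \ref{lem:asym} (b), this region gives the stated expectation. It contributes $O(\alpha^2(L^2\eps^6+\eps^5))$ to $\|S_1\|_*^2$. For $|p|>r$ we use
$$
T_\sigma(p)\phi(p)=\big(E_\sigma(\tilde p)-E_\sigma+\tfrac12(p^2-\tilde p^2)+(p-\tilde p)\cdot v_\sigma\big)\phi(p).
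$$
By Lemma \ref{lem:an} (a), $\la\phi,v_\sigma\phi\ra=\nabla E_\sigma(\tilde p)-\tilde p=O(\alpha|\tilde p|)$. It follows that $\|v_\sigma\phi\|^2\le2\la\phi,H_\sigma(0)\phi\ra\le C\alpha$. So the vector $(T_\sigma(p)-p^2/2m)\phi$ has norm $O(\sqrt\alpha(|p|+p^2))$, and its component along $\phi$ is $O(\alpha p^2)$. Since $T_\sigma(p)\ge c\min(p^2,1)$, this region contributes $O(\alpha\eps^5r^{-5})=o(\alpha\eps^4)$ to both quantities.

\step2 We have $\|S_2\|_*^2\le\alpha\eps^4(CL^{-1/2}+o(1))$ and
$$
\la J\varphi_\eps,S_2\ra=2\pi g_\sigma\eps^4|\varphi(0)|^2+o(\alpha\eps^4).
$$

By Taylor's formula,
\begin{equation}\label{eq:phi}
\phi(p')-\phi(p)=\sum_j(p'-p)_j\psi^j_\sigma+O\big(\sqrt\alpha\,r^{-2}|p-p'|(|p|+|p'|)\big).
\end{equation}
For $|p|\le1$, \eqref{eq:vel} and Lemma \ref{lem:gap} (b) give $T_\sigma(0)+p^2\le2T_\sigma(p)+2p^2\le CT_\sigma(p)$. By \eqref{eq:conv} and Lemma \ref{lem:asym} (d), the main term of \eqref{eq:phi} thus contributes to $\|S_2\|_*^2$ at most
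$$
C\eps^5\sum_j\int\frac{\la\psi^j_\sigma,(T_\sigma(0)+p^2)^{-1}\psi^j_\sigma\ra}{p^2}\,dp
\le\frac{C\alpha\eps^5}{\sqrt\sigma}=\frac{C\alpha\eps^4}{\sqrt L}.
$$
The remainder contributes $O(\alpha\eps^5r^{-4})$. For $|p|>1$ we use $\|\phi(p')-\phi(p)\|\le C\sqrt\alpha$, which gives $O(\alpha\eps^5)$.

In the expectation, $\overline{\hat\varphi_\eps(p)}\hat\varphi_\eps(p')$ is real and symmetric. So only the real part of $\la\phi(p),\phi(p')\ra$ matters, and
$$
\la J\varphi_\eps,S_2\ra=\frac\eps{4\pi^2}\iint\overline{\hat\varphi_\eps(p)}\hat\varphi_\eps(p')\,\frac{\|\phi(p)-\phi(p')\|^2}{|p-p'|^2}\,dp\,dp' .
$$
The quotient is at most $C\alpha r^{-2}$. With \eqref{eq:phi} it therefore equals $g_\sigma+O(\alpha r^{-3}(|p|+|p'|)^{1/2})$. The constant gives the stated term, and the error is $O(\alpha\eps^{9/2}r^{-3})$.

\medskip
Steps 1 and 2 and \eqref{eq:temple} give the formula for $\mu$. They also give $\|u\|\le C\eps$. Since $(J-J_0)\varphi_\eps\to0$, this proves (b) for a suitable phase of $\Phi$.
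\end{proof}

We now restore the soft photons, and allow constants to depend on $L$. Conjugate $H_{\rm at}$ with $e^{i(P_f-P_f^s)\cdot x}$. Then pass to atomic units: multiply $x$ by $\eps$, and divide energies and soft momenta by $\eps^2$. The operator $H_{\rm at}-E_\sigma$ becomes
$$
\sH=\sh+H_f^s+\eps A_s(\eps x)\cdot\sw+\tfrac12\eps^2A_s(\eps x)^2 .
$$
Here $\sh=\eps^{-2}\HA$, $\sw=i[\sh,x]$, and the soft field has the coupling function $G$ with cutoff $L$. Put $\sv=i[\sH,x]=\sw+\eps A_s(\eps x)$ and $\mu'=\eps^{-2}\mu$. We write $\Phi$ for $\Phi\otimes\Omega$, and let $J_0$ act as the identity on soft photons.

Let $\|u\|_{\pm}=\|(\eps^{-2}T+H_f^s+1)^{\pm1/2}u\|$. Lemma \ref{lem:soft} (b) with $\varrho=\sqrt\sigma$, \eqref{eq:A2}, and \eqref{eq:vel} with $|\xi|=\eps$ give
\begin{equation}\label{eq:forms}
\|(\sH-\sh-H_f^s)u\|_-\le C\eps\|u\|_+,\qquad\|\sw u\|_-+\|\sv u\|_-\le C\|u\|_+ .
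\end{equation}
In particular $\|\cdot\|_+$ is uniformly equivalent to the form norm of $\sH$. Finally define
\begin{equation}\label{eq:B}
B(y)=\int_0^L\frac{y\,k^2\,dk}{k+y}=\frac{L^2}2y-Ly^2+y^3\log\frac{L+y}y,\qquad
\beta_L=\sum_j\la x_j\varphi,B(X)x_j\varphi\ra .
\end{equation}
For negative $y$ we take the boundary value from $\im y<0$. On $\{\im y\le0,\ \re y\ge-L/2\}$ the function $B$ is continuous and has a limit at infinity.

\begin{lemma}\label{lem:pull}
Suppose that $(\sH-z)u=s\Phi$, where $\|u\|\le1$, $|s|\le\alpha\eps^2$ and $z-e_n\to0$. Assume either that $\im z>0$ and $u$ lies in the sector, or that $n=1$ and $z=\inf\spec\sH$. Then
$$
s=(\mu'+\gamma\eps^2\beta_L-z)\la\Phi,u\ra+o(\alpha\eps^2).
$$
\end{lemma}

\begin{proof}
We argue along sequences $(\eps,\alpha)$ and pass freely to subsequences. In particular we may assume that $m$ converges, and use its limit in limiting expressions.

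\step1 If $|F|+|\nabla F|\le1+x^2$, then $\|F(x)u\|_++\|F(x)\Phi\|_+\le C$.

\medskip
For real bounded Lipschitz functions $F$,
$$
\la Fu,(\sH-\re z)Fu\ra=\re\la F^2u,s\Phi\ra+\tfrac12\|(\nabla F)u\|^2 .
$$
There is an analogous identity for $\sh$ and $\Phi$. By \eqref{eq:hardy}, used also for $\sigma=0$, and by $E\ge E_\sigma$, both $\sh$ and $\sH$ are at least $c|x|^{-2}-|x|^{-1}$. Take truncations of $F=e^{a|x|}$ with a small fixed $a>0$. Since $e_n<0$, we obtain first $\|e^{a|x|}\Phi\|\le C$ and then $\|e^{a|x|}u\|\le C$. A second use of the identities proves the claim.

\step2 Along a subsequence, $\la\Phi,u\ra\to c_*$ and $J_0^*u\to c_*\,\varphi\otimes\Omega$ weakly. Moreover,
\begin{equation}\label{eq:strong}
F(\sH)J_0-J_0F(h+H_f^s)\to0\quad\text{strongly}
\end{equation}
for every bounded continuous $F$ with a limit at $+\infty$.

\medskip
For $F(y)=(y+C)^{-1}$, \eqref{eq:strong} follows from \eqref{eq:forms} and Lemma \ref{lem:hard} (a). Indeed, the compressions of $h$ to $|p|\le r/\eps$ converge to $h$ in the strong resolvent sense, and $J-J_0\to0$ strongly. The general case follows by the Stone--Weierstrass theorem.

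Since $(\sH-e_n)u\to0$, every weak limit of $J_0^*u$ lies in $\ker(h+H_f^s-e_n)=\ker(h-e_n)\otimes\Omega$. Under either hypothesis it is a multiple of $\varphi\otimes\Omega$. Lemma \ref{lem:hard} (b) identifies the coefficient.

\step3 With $\mathcal G(y)=\int_0^Lk(k+y)^{-1}dk$ we have
\begin{equation}\label{eq:dip}
s=\Big(\mu'-z+\frac34\gamma\eps^2L^2\Big)\la\Phi,u\ra-\gamma\eps^2\sum_j\la\sw_j\Phi,\mathcal G(\sH-z)\sv_ju\ra+o(\alpha\eps^2).
\end{equation}

Take the inner product of $(\sH-z)u=s\Phi$ with $\Phi$. The vacuum expectation of $A_s^2$ is $\frac32\gamma L^2$. The two-photon part of $\alpha^{-1}A_s(\eps x)^2\Phi$ is $J_0f+o(1)$ for a fixed two-photon vector $f$. By Step 2 it contributes $o(\alpha\eps^2)$.

For the linear term we use the pull-through formula. As $\Phi$ contains no soft photons, it reads
\begin{equation}\label{eq:pt}
a(k)u=-\eps(\sH+|k|-z)^{-1}G(k)\cdot\sv\,e^{-i\eps k\cdot x}u,\qquad|k|\le L .
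\end{equation}
The exponential commutes with $G(k)\cdot\sv$ because $k\cdot G(k)=0$. So the linear term equals
$$
-\eps^2\int\big\la G(k)\cdot\sw\,e^{-i\eps k\cdot x}\Phi,\ (\sH+|k|-z)^{-1}G(k)\cdot\sv\,e^{-i\eps k\cdot x}u\big\ra\,dk .
$$
To remove the exponentials we use the bound
\begin{equation}\label{eq:sing}
\Big|\int_0^L\la f_1(k),(\sH+k-z)^{-1}f_2(k)\ra\,k\,dk\Big|\le C\|f_1\|_{C^2}\|f_2\|_{C^2},
\end{equation}
where the values of $f_1,f_2$ are measured in $\|\cdot\|_-$. To prove it, expand $|f_2(k)\ra\la f_1(k)|$ to first order about $k=L$, with integral remainder. The $k$-integration then produces only the functions
$$
\mathcal G(y)\qquad\text{and}\qquad\int_0^t\frac{(t-k)k\,dk}{k+y},\quad0\le t\le L,
$$
evaluated at $y=\sH-z$. They are Cauchy integrals of functions that are Lipschitz except for a jump at $k=L$. Hence they are $O((1+|y|)^{-1})$ for $\re y\ge-L/2$, uniformly in $\im y$. For large $L$ this covers the spectrum of $\sH-z$, and \eqref{eq:sing} follows.

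Fix a direction and a polarization. By Step 1, $(e^{-i\eps k\cdot x}-1)u$ and $(e^{-i\eps k\cdot x}-1)\Phi$ are $O(\eps)$ in $\|\cdot\|_+$, together with two derivatives in $|k|$. By \eqref{eq:forms} and \eqref{eq:sing}, replacing the exponentials by one costs $O(\alpha\eps^3)$. Now \eqref{eq:angle} gives \eqref{eq:dip}.

\step4 The sum in \eqref{eq:dip} equals $(\frac34L^2-\beta_L)\la\Phi,u\ra+o(1)$.

\medskip
We have $\sw\Phi=i(\sh-\mu')x\Phi$ and $\sv u=i(\sH-z)xu-isx\Phi$. Also $y\mathcal G(y)=L^2/2-B(y)/y$. Up to $O(|s|)$ the sum is therefore
$$
\frac{L^2}2\sum_j\la(\sh-\mu')x_j\Phi,x_ju\ra-\sum_j\Big\la(\sh-\mu')x_j\Phi,\frac{B(\sH-z)}{\sH-z}\,x_ju\Big\ra .
$$
The identity $[x_j,[x_j,\sh]]=-1$ gives $2x_j(\sh-\mu')x_j\Phi=\Phi+(\sh-\mu')x_j^2\Phi$. By \eqref{eq:forms} and Step 1, we may replace $\sh-\mu'$ by $\sH-\bar z$ on $x_j\Phi$ and on $x_j^2\Phi$, with an error $o(1)$ in $\|\cdot\|_-$. Since $(\sH-z)u\to0$, the first term becomes $\frac34L^2\la\Phi,u\ra+o(1)$.

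As $B(y)/y=O((1+|y|)^{-1})$, the second sum becomes $\sum_j\la x_j\Phi,B(\sH-z)x_ju\ra+o(1)$. By Step 1, $x_j\Phi=J_0(x_j\varphi\otimes\Omega)+o(1)$, and $x_jJ_0^*u$ is bounded. Step 2 now shows that this sum tends to $c_*\beta_L$.

Inserting Step 4 in \eqref{eq:dip} proves the lemma.
\end{proof}

\noindent{\it Proof of Theorem \ref{thm:main}.}
We have $Xx_j\varphi=-ip_j\varphi/m$ and the sum rules \cite{BS}
$$
\sum_j\la x_j\varphi,Xx_j\varphi\ra=\frac3{2m},\qquad
\sum_j\la p_j\varphi,Xp_j\varphi\ra=2\pi|\varphi(0)|^2=\frac{2m^3}{n^3}\delta_{l0}.
$$
Moreover $p_j\varphi\in H^{5/4}(\R^3)=D(|X|^{5/8})$. So \eqref{eq:B} and dominated convergence give
\begin{align*}
\beta_L={}&\frac{3L^2}{4m}-\frac L{m^2}\|p\varphi\|^2+\frac{2\pi|\varphi(0)|^2}{m^2}\log L\\
&-\frac1{m^2}\sum_j\la p_j\varphi,X\log(X-i0)\,p_j\varphi\ra+\eta_L .
\end{align*}
Here and below $\eta_L$ denotes a quantity that tends to zero as $L\to\infty$, uniformly in $\alpha$ and $\eps$.

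We add $\gamma\eps^4\beta_L$ to $E_\sigma+\mu$. The terms in $L^2$ cancel by Lemma \ref{lem:asym} (a). The terms in $L$ cancel by Lemma \ref{lem:hard} (b), and those in $\log L$ by Lemma \ref{lem:asym} (c). What remains is
\begin{equation}\label{eq:sum}
E_\sigma+\mu+\gamma\eps^4\beta_L=\lambda_{nl}+\alpha\eps^4(\eta_L+o(1)).
\end{equation}

\medskip\noindent
(a). For all values of the charge and the cutoff, $H_{\rm at}$ has a normalized ground state $u$, by \cite{GLL}. Let $z=\inf\spec\sH$. By \eqref{eq:forms} and Lemma \ref{lem:hard} (a), $z=e_1+o(1)$ and $\la u,\sh u\ra\le e_1+o(1)$. In \eqref{eq:pt} write
$$
\sv\,e^{-i\eps k\cdot x}u=i(\sH-z)xu+\sv(e^{-i\eps k\cdot x}-1)u .
$$
Step 1 of Lemma \ref{lem:pull} and \eqref{eq:forms} then give $\|a(k)u\|\le C\eps|G(k)|$. So the expected number of soft photons tends to zero. Since $\Phi$ is the ground state of $\sh$, with a uniform gap, $|\la\Phi,u\ra|\to1$. Lemma \ref{lem:pull} with $s=0$ yields $z=\mu'+\gamma\eps^2\beta_L+o(\alpha\eps^2)$. Now use \eqref{eq:sum} and let $L\to\infty$.

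\medskip\noindent
(b). Put $Y=(H_{\rm at}-\re\lambda_{nl})/(\alpha\eps^4)$, and identify operators and vectors with their images in atomic units. For fixed $\zeta$ with $\im\zeta\ge1$, the vector $u=(Y-\zeta)^{-1}\Phi$ satisfies the hypotheses of Lemma \ref{lem:pull} with
$$
s=\alpha\eps^2,\qquad z=\eps^{-2}(\re\lambda_{nl}-E_\sigma)+\alpha\eps^2\zeta .
$$
By Lemmas \ref{lem:asym} (a) and \ref{lem:hard} (b), $\Phi-\Psi_{nl}\to0$. Thus Lemma \ref{lem:pull} and \eqref{eq:sum} give
$$
1=\big(-\tfrac i2m\Gamma_{nl}-\zeta\big)\la\Psi_{nl},(Y-\zeta)^{-1}\Psi_{nl}\ra+\eta_L+o(1).
$$
Neither $Y$ nor $\Psi_{nl}$ depends on $L$, so we may drop $\eta_L$.

Consider any sequence with $\eps\to0$ along which $m$ converges. The Stieltjes transform of the spectral measure of $Y$ in the state $\Psi_{nl}$ converges to $(-\frac i2m\Gamma_{nl}-\zeta)^{-1}$. This is the transform of the Cauchy distribution of half-width $m\Gamma_{nl}/2$, or of $\delta_0$ if $\Gamma_{nl}=0$. The measures therefore converge weakly, and their Fourier transforms converge uniformly on compact sets to $e^{-m\Gamma_{nl}|t|/2}$. This is (b). \qed

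\section*{Appendix}

\noindent{\it Proof of Lemma \ref{lem:pos}.}
We use Hiroshima's functional integral \cite{Hi07} together with the positivity established in \cite{Hi00}. There is a probability space $\mathcal Q$ and an identification $\FF\cong L^2(\mathcal Q)$, with $\Omega=1$, in which
\begin{equation}\label{eq:FK}
e^{-\tau H(P)}=\mathbb E\big[e^{iP\cdot\mathsf b_\tau}\mathcal S_\tau\big],\qquad\tau>0 .
\end{equation}
The identification is the Schr\"odinger representation composed with $\Gamma(i)$. In \eqref{eq:FK}, $\mathsf b$ is three-dimensional Brownian motion. The operator $\mathcal S_\tau$ is a positivity improving contraction, which depends on the path but not on $P$.

Explicitly, $\mathcal S_\tau=\mathcal J_0^*U\mathcal J_\tau e^{-iP_f\cdot\mathsf b_\tau}$, where $\mathcal J_\tau$ are the Euclidean embeddings. The Weyl operator $U$ acts as a translation of the field followed by multiplication with a strictly positive function. So $\mathcal S_\tau$ improves positivity because $\mathcal J_0^*\mathcal J_\tau=e^{-\tau H_f}$ does.

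The formula remains valid if $G$ is multiplied by a bounded real radial function. It factorizes over disjoint shells of photon momenta, and so it also holds on each $\FF_\sigma$.

\medskip\noindent
(a). The operator in question is the fiber Hamiltonian on $\FF_{\sigma'}$ with the soft coupling multiplied by $t$. By \eqref{eq:FK} its lowest energy is smallest at $P=0$. Bounded functions are dense in $L^2(\mathcal Q)$ and are dominated by multiples of $\Omega$. Hence the lowest energy at $P=0$ equals
$$
-\lim_{\tau\to\infty}\tau^{-1}\log\mathbb E\la\Omega,\mathcal S_\tau\Omega\ra .
$$
The number $\la\Omega,\mathcal S_\tau\Omega\ra$ is the product of the corresponding number for $H_\sigma$ and a soft factor in $(0,1]$. So the limit is at least $E_\sigma$.

\medskip\noindent
(b). Consider unit vectors $u=\sum_je^{i\vartheta_j}u_j$, where the finitely many $u_j\ge0$ have disjoint supports. They are dense in the unit sphere. We have
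$$
\la u,e^{-\tau H_\sigma(P)}u\ra=\mathbb E\sum_{j,j'}\la u_j,\mathcal S_\tau u_{j'}\ra\cos(P\cdot\mathsf b_\tau+\vartheta_{j'}-\vartheta_j).
$$
Use $\sum_je^{iN\vartheta_j}u_j$ as a trial state at momentum $NP$. The inequality $\cos N\vartheta\ge N^2\cos\vartheta-(N^2-1)$ gives
$$
e^{-\tau E_\sigma(NP)}\ge N^2e^{-\tau E_\sigma(P)}-(N^2-1)e^{-\tau E_\sigma}.
$$
Both sides equal one at $\tau=0$. Comparing their derivatives there proves (b).

\medskip\noindent
(c). For $P=0$ this is the Perron--Frobenius theorem. Suppose that $P\ne0$, $H(P)u=Eu$ and $\|u\|=1$. Write $u=u_1+u_2$ with disjoint supports, where $u_1\ne0$ has its phase in an arc of length $\pi/8$. For all $j,j'\in\{1,2\}$,
$$
\re\big(e^{iP\cdot\mathsf b_\tau}\la u_j,\mathcal S_\tau u_{j'}\ra\big)\le\la|u_j|,\mathcal S_\tau|u_{j'}|\ra .
$$
The event $|P\cdot\mathsf b_\tau-\pi|\le\pi/4$ has positive probability. On it, for $j=j'=1$, the left side is at most zero and the right side is positive. Hence
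$$
e^{-\tau E}=\la u,e^{-\tau H(P)}u\ra<\la|u|,e^{-\tau H(0)}|u|\ra\le e^{-\tau E},
$$
which is impossible. \qed

\end{document}
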